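\documentclass[12pt]{amsart}
\usepackage{amssymb,dsfont,mathrsfs}
\usepackage{hyperref}

\newcommand{\cat}{\mathscr{C}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\unit}{\mathds{1}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Chromatic morphisms and semiprime smash products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pigeonhole inequality in unitary fusion categories by cutting one
red circle at several places. It implies that the smash product of any
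semiprime algebra with a finite dimensional Kac algebra is semiprime. This
answers the question of Cohen and Fischman for all known semisimple Hopf
algebras in characteristic zero. We also obtain the Bergman--Isaacs theorem
for these Hopf algebras, with the optimal exponent. For an arbitrary
semisimple Hopf algebra in characteristic zero, we reduce both problems to the
boundedness of certain braid group representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the theory of finite groups acting on noncommutative rings goes back
to a theorem of Bergman and Isaacs \cite{BI}: if a finite group $G$ acts on a
non-unital ring without $|G|$-torsion and fixes no non-zero element, then the
ring is nilpotent. A closely related theorem of Fisher and Montgomery
\cite{FM} says that the skew group ring of $G$ over a semiprime ring without
$|G|$-torsion is semiprime. Cohen and Montgomery \cite{CM} proved the analogue
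for $G$-gradings. These results led Cohen and Fischman \cite{CF} to ask the
following question, see also \cite[Section 7.4]{Mo}.
\begin{quote}
\emph{Let $H$ be a finite dimensional semisimple Hopf algebra acting on a
semiprime algebra $A$. Is the smash product $A\#H$ semiprime?}
\end{quote}
Whether the Bergman--Isaacs theorem holds for such $H$ is a companion problem.
Bahturin and Linchenko \cite{BL} showed that it is equivalent to asking whether
$A$ satisfies a polynomial identity whenever the algebra of invariants $A^H$
does. Both problems are surveyed in \cite{Sk}.

The positive answers known to us are of two kinds. Some put a finiteness
condition on $A$: it satisfies a polynomial identity \cite{LM}, or is
Noetherian \cite{SVO}, or is an object of a finite tensor category \cite{CST}.
The others build $H$ from group algebras and their duals by extensions and
twists \cite{MS1,MS2}. In this paper we solve both problems for all Kac
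algebras, with no condition on $A$ and without any structure theory of $H$. We
show that $A^H=0$ implies $A^{\dim H}=0$, which is optimal. For group actions
this exponent was obtained in \cite{BI} when the group is solvable, while the
general bounds known to us are at least exponential in $|G|$. We do not settle
the two problems for arbitrary semisimple Hopf algebras. In characteristic
zero, however, every known example is covered by our theorems, and we show
that the general case follows from the property~F conjecture.

Our terminology comes from the work of Costantino, Geer, Patureau-Mirand and Turaev
on 3-manifold invariants \cite{CGPT}. They cut a family of blue strands with a
morphism $\Lambda$ which factors through copies of the unit object, and they
evaluate red circles with a chromatic morphism. The latter is defined by the
requirement that a red circle which is cut once disappears. In a fusion
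category it amounts to the classical Kirby color. We cut a single red circle
along several nested arcs. One arc cancels the circle, and each further arc
projects a block of consecutive strands onto its invariants. The cuts are
commuting projections, so they can be counted like points in boxes. The
counting is modelled on the pigeonhole proof for graded rings \cite{CR}, and
the use of positivity recalls the Pimsner--Popa inequality \cite{PP}.

\section{Main results and open problems}\label{S:main}

\subsection{The pigeonhole inequality}\label{SS:ineq}
Let $\cat$ be a unitary fusion category, see Section~\ref{S:setup} for details.
Let $I$ be a set of representatives of its simple objects, $d_S$ the dimension
of $S\in I$, and $\DD=\sum_{S\in I}d_S^2$. For $V\in\cat$, the \emph{cutting
morphism} $\Lambda_V\in\End(V)$ is the projection onto the largest subobject
of $V$ which is a sum of copies of $\unit$.

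Consider a product $Y=X_1\otimes\cdots\otimes X_N$ of objects of $\cat$. Drawn
as $N$ parallel strands, it has $N+1$ \emph{gaps}, which we number
$0,\dots,N$ from left to right. Put $Y_{ij}=X_{i+1}\otimes\cdots\otimes X_j$,
with $Y_{ii}=\unit$. To a set of gaps $J=\{j_0<\cdots<j_t\}$ we associate the
projection
\begin{equation}\label{E:PJ}
P_J=\Id_{Y_{0j_0}}\otimes\Lambda_{Y_{j_0j_1}}\otimes\cdots\otimes
\Lambda_{Y_{j_{t-1}j_t}}\otimes\Id_{Y_{j_tN}}\in\End(Y).
\end{equation}
The next theorem is proved in Section~\ref{SS:proofineq}.

\begin{theorem}\label{T:ineq}
For every $t\geq1$, the following inequality holds in the $C^*$-algebra
$\End(Y)$:
\[
\sum_{|J|=t+1}P_J\ \geq\ (N+1-t\DD)\,\Id_Y .
\]
In particular, the left hand side is invertible when $N+1>t\DD$.
\end{theorem}

Suppose that $\cat$ consists of $G$-graded vector spaces and that $X_i$ has
degree $g_i$. Then the theorem says that $t+1$ of the partial products
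$1,\,g_1,\,g_1g_2,\dots,\,g_1\cdots g_N$ coincide as soon as $N+1>t|G|$. In
general the projections $P_J$ do not commute with each other.

\subsection{The Bergman--Isaacs theorem}
All Hopf algebras below are finite dimensional.

\begin{definition}\label{D:unitary}
A semisimple Hopf algebra $H$ over a field $\kk$ of characteristic zero is
\emph{of unitary type} if there are a subfield $\kk_0\subset\kk$, a
$\kk_0$-form $H_0$ of $H$ and an embedding $\kk_0\to\CC$ such that the category
of finite dimensional $H_0\otimes_{\kk_0}\CC$-modules is tensor equivalent to a
unitary fusion category.
\end{definition}

Kac algebras, that is, finite dimensional Hopf $C^*$-algebras, are of unitary
type, and so are their duals. This includes $\kk G$ and its dual $\kk^G$ for
every finite group $G$. More generally, all weakly group-theoretical fusion
categories are unitary \cite{GHR}, and no semisimple complex Hopf algebra is
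known whose module category is not weakly group-theoretical, see
\cite[Question 2]{ENO}. It is an open question whether every semisimple
complex Hopf algebra is a Kac algebra \cite{An}.

For an associative algebra $A$, possibly without unit, let
$\widehat A=\kk\oplus A$ be the algebra obtained by adjoining a unit. We stress
that $A$ is not assumed to carry an involution or a norm. The following two
statements are proved in Section~\ref{SS:proofBI}.

\begin{theorem}\label{T:BI}
Let $H$ be of unitary type and of dimension $n$. Let $A$ be an $H$-module
algebra, possibly without unit. Then for every $t\geq1$,
\[
A^{tn}\subset\widehat A\,(A^H)^t\,\widehat A .
\]
In particular, $(A^H)^t=0$ implies $A^{tn}=0$. For no $t$ and $n$ can the
exponent $tn$ be lowered.
\end{theorem}

\begin{corollary}\label{C:BI}
Let $H$ be of unitary type and of dimension $n$.
\begin{enumerate}
\item If $A$ is an $H$-module algebra and $A^H$ satisfies a polynomial
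identity, then so does $A$.
\item Let $A$ be a unital $H$-module algebra generated by a finite dimensional
submodule $V$, and assume that $A^H$ is central in $A$. Then
$A=\sum_{i<n}V^iA^H$, and the algebra $A^H$ is generated by the spaces
$(V^i)^H$ with $i\leq n$.
\item For every finite group $G$ there is an integer $c\geq1$ such that
$A^{|G|}=0$ for every ring $A$ without $c$-torsion on which $G$ acts with
$A^G=0$.
\end{enumerate}
\end{corollary}

Claim (2) extends Noether's degree bound. It applies, for example, to all
quantum commutative algebras over a quasitriangular $H$ of unitary type. Claim
(3) applies to all torsion free rings, and to algebras over fields of all but
finitely many characteristics.

\subsection{Semiprime smash products}
In this subsection algebras are unital. An $H$-module algebra is
\emph{$H$-semiprime} if it has no non-zero nilpotent $H$-stable ideal. A
semiprime $H$-module algebra is clearly $H$-semiprime. We write $\rad(A)$ for
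the prime radical of $A$. Our main theorem is proved in
Section~\ref{SS:proofCF}.

\begin{theorem}\label{T:CF}
Let $H$ be a Hopf algebra of unitary type.
\begin{enumerate}
\item If $A$ is an $H$-semiprime $H$-module algebra, then $A\#H$ and $A^H$ are
semiprime.
\item If $A\subset B$ is an $H$-Galois extension, for instance a crossed
product, and $A$ is semiprime, then $B$ is semiprime.
\item Assume that $H^*$ is also of unitary type, as is the case for Kac
algebras. Then for every $H$-module algebra $A$, the ideal $\rad(A)$ is
$H$-stable and $\rad(A\#H)=\rad(A)\#H$.
\end{enumerate}
\end{theorem}

\subsection{Module categories}
Theorem~\ref{T:CF} has a version which needs no fiber functor. It therefore
applies to all unitary fusion categories, including those coming from quantum
groups at roots of unity and from subfactors of finite depth.

Let $\MM$ be a $\CC$-linear additive category with a linear left action of
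$\cat$. We make no finiteness assumption on $\MM$. For an ideal $\JJ$ of
morphisms of $\MM$, let $\overline\JJ$ be the ideal generated by the morphisms
$\Id_X\otimes f$ with $X\in\cat$ and $f\in\JJ$. It is the smallest
$\cat$-stable ideal containing $\JJ$. In Section~\ref{SS:proofmod} we prove the
following.

\begin{theorem}\label{T:mod}
Let $\cat$ be a unitary fusion category. If $\JJ^t=0$, then
$\overline\JJ^{\,m}=0$ for every integer $m>(t-1)\DD$.
\end{theorem}

\subsection{Braid group representations}
Unitarity can be replaced by a condition on the Drinfeld double $D(H)$. Its
$R$-matrix makes the braid group on $r$ strands act on $D(H)^{\otimes r}$. The
next theorem is proved in Section~\ref{S:braid}.

\begin{theorem}\label{T:braid}
Let $H$ be a semisimple complex Hopf algebra of dimension $n$. Assume that for
every $r$ the image of the braid group in $GL(D(H)^{\otimes r})$ is relatively
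compact. Then $A^{n^2}\subset\widehat A\,A^H\widehat A$ for every $H$-module
algebra $A$, and Claims {\rm(1)} and {\rm(2)} of Theorem~\ref{T:CF} hold
for~$H$.
\end{theorem}

The property F conjecture of Naidu and Rowell \cite{NR} predicts that these
images are finite for every semisimple $H$. It thus implies a positive answer
to the question of Cohen and Fischman over $\CC$. As the proof shows, the same
then holds over every field of characteristic zero.

\subsection{Open problems}
We list three things which our method leaves open.
\begin{enumerate}
\item We cannot remove the hypothesis of unitarity, or its substitute in
Theorem~\ref{T:braid}. Is the sum in Theorem~\ref{T:ineq} invertible for large
$N$ in every complex fusion category?
\item Positivity gives no control over small primes. Can one take $c=|G|$ in
Claim (3) of Corollary~\ref{C:BI}? The question of Cohen and Fischman also
remains open in positive characteristic.
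\item Is the Jacobson radical of a module algebra over a Kac algebra stable?
For partial results see \cite{LMS}.
\end{enumerate}

\section{The algebraic setup}\label{S:setup}

\subsection{Unitary fusion categories}
A \emph{unitary fusion category} is a $C^*$-tensor category with duals, direct
sums and subobjects, whose unit is simple and which has finitely many simple
objects up to isomorphism, see \cite[Chapter 2]{NT}. We assume that it is
strict and write $f^\dagger$ for the adjoint of a morphism $f$. Each $\End(V)$
is a finite dimensional $C^*$-algebra. The standard duality morphisms make
$\cat$ spherical, and the resulting dimensions are the Frobenius--Perron
dimensions.

For $S\in I$, let $r_S:\unit\to S^*\otimes S$ be the standard coevaluation, so
that $r_S^\dagger r_S=d_S$. The \emph{partial trace} of
$f\in\End(S\otimes V)$ is
\[
\ptr_S(f)=(r_S^\dagger\otimes\Id_V)(\Id_{S^*}\otimes f)(r_S\otimes\Id_V)
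\in\End(V).
\]
This formula shows that $\ptr_S$ sends positive elements to positive elements
and that
\begin{equation}\label{E:ptr}
\ptr_S\big(f\,(\Id_S\otimes a)\big)=\ptr_S(f)\,a,\qquad
\ptr_S(f\otimes\Id_W)=\ptr_S(f)\otimes\Id_W
\end{equation}
for $a\in\End(V)$ and $W\in\cat$. By sphericity, $f$ and $\ptr_S(f)$ have the
same categorical trace.

\subsection{Cutting morphisms}
As in \cite{CGPT}, we have $\Lambda_V=\sum_ix_iy_i$, where $\{x_i\}$ is a basis
of $\Hom(\unit,V)$ and $\{y_i\}$ is the dual basis of $\Hom(V,\unit)$. The
family $(\Lambda_V)_V$ is a natural endomorphism of the identity functor.
Taking $\{x_i\}$ orthonormal, we get $y_i=x_i^\dagger$, so $\Lambda_V$ is an
orthogonal projection.

\begin{lemma}\label{L:cut}
For all $U,V\in\cat$,
\[
(\Lambda_U\otimes\Id_V)\,\Lambda_{U\otimes V}
=\Lambda_{U\otimes V}\,(\Lambda_U\otimes\Id_V)=\Lambda_U\otimes\Lambda_V .
\]
\end{lemma}
\begin{proof}
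The first equality is naturality. For $x:\unit\to U$, naturality also gives
$\Lambda_{U\otimes V}(x\otimes\Id_V)=x\otimes\Lambda_V$. Apply this to each
term of $\Lambda_U=\sum_ix_iy_i$.
\end{proof}

\subsection{Red circles}
For $Y\in\cat$, consider the $C^*$-algebra and the linear map
\[
\mathfrak A_Y=\bigoplus_{S\in I}\End(S\otimes Y),\qquad
\Phi_Y:\mathfrak A_Y\to\End(Y),\quad
\Phi_Y(f)=\sum_{S\in I}d_S\ptr_S(f_S).
\]
Thus $\Phi_Y$ closes the leftmost strand into a red circle and evaluates it
with the chromatic morphism of \cite[Section 2.4]{CGPT}. The map $\Phi_Y$
preserves positivity, and $\Phi_Y(1)=\DD\,\Id_Y$. The next lemma is the
defining identity of a chromatic morphism. We include its proof.

\begin{lemma}\label{L:chrom}
For every $V\in\cat$, we have
$\sum_{S\in I}d_S\ptr_S(\Lambda_{S\otimes V})=\Id_V$.
\end{lemma}
\begin{proof}
Both sides are natural in $V$, so we may take $V$ simple. Then
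$\Lambda_{S\otimes V}=0$ unless $S\cong V^*$. In that case
$\Lambda_{S\otimes V}$ projects onto one copy of $\unit$ and has trace $1$.
Its partial trace is therefore $d_V^{-1}\Id_V$, and $d_S=d_V$.
\end{proof}

\section{Proof of Theorems \ref{T:ineq} and \ref{T:mod}}

\subsection{Proof of Theorem \ref{T:ineq}}\label{SS:proofineq}
For each gap $j$, define $\pi_j\in\mathfrak A_Y$ by
\[
(\pi_j)_S=\Lambda_{S\otimes Y_{0j}}\otimes\Id_{Y_{jN}} .
\]
It cuts the red strand together with the first $j$ blue strands. For a
non-empty set of gaps $J$, put $\pi_J=\prod_{j\in J}\pi_j$. When $J$ has one
element, Formula \eqref{E:PJ} gives $P_J=\Id_Y$.

\begin{lemma}\label{L:multi}
The $\pi_j$ are commuting orthogonal projections, and $\Phi_Y(\pi_J)=P_J$ for
every non-empty $J$.
\end{lemma}
\begin{proof}
Let $i<j$. Lemma~\ref{L:cut} with $U=S\otimes Y_{0i}$ and $V=Y_{ij}$ gives
\[
(\pi_i\pi_j)_S=(\pi_j\pi_i)_S=(\pi_i)_S\,(\Id_S\otimes P_{\{i,j\}}).
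\]
Let $J=\{j_0<\cdots<j_t\}$. We apply this formula to the pairs
$(j_{t-1},j_t),\dots,(j_0,j_1)$ in turn and obtain
\[
(\pi_J)_S=(\pi_{j_0})_S\,(\Id_S\otimes P_J).
\]
By Formula \eqref{E:ptr}, $\Phi_Y(\pi_J)=\Phi_Y(\pi_{j_0})P_J$. By Formula
\eqref{E:ptr} and Lemma~\ref{L:chrom} with $V=Y_{0j_0}$, we have
$\Phi_Y(\pi_{j_0})=\Id_Y$.
\end{proof}

Since the $\pi_j$ commute, they can be diagonalized simultaneously. On a joint
eigenspace where exactly $m$ of them equal $1$, the element $\sum_j\pi_j$ acts
by $m$ and the element $\sum_{|J|=t+1}\pi_J$ acts by $\binom m{t+1}$. For every
integer $m\geq0$ we have $\binom m{t+1}\geq m-t$. Indeed, this is clear for
$m\leq t$, and for $m>t$ there are $m-t$ subsets of size $t+1$ of
$\{1,\dots,m\}$ which contain $\{1,\dots,t\}$. Hence
\[
\sum_{|J|=t+1}\pi_J\ \geq\ \sum_{j=0}^N\pi_j-t\qquad\text{in }\mathfrak A_Y .
\]
Apply $\Phi_Y$. By Lemma~\ref{L:multi}, the left hand side becomes
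$\sum_{|J|=t+1}P_J$ and the right hand side becomes $(N+1-t\DD)\Id_Y$. This
proves the theorem.\qed

\subsection{Proof of Theorem \ref{T:mod}}\label{SS:proofmod}
The case $t=1$ is trivial. Let $t\geq2$ and write $m=N+1$. The ideal
$\overline\JJ^{\,m}$ is generated by morphisms of the form
\[
w=(\Id_{X_N}\otimes f_N)\,g_N\cdots(\Id_{X_1}\otimes f_1)\,g_1\,
(\Id_{X_0}\otimes f_0),
\]
where $f_i:U_i\to V_i$ lies in $\JJ$ and
$g_i:X_{i-1}\otimes V_{i-1}\to X_i\otimes U_i$ is arbitrary. We must show that
$w=0$.

Put $Z_i=X_{i-1}^*\otimes X_i$. By duality, $g_i$ corresponds to a morphism
$\widetilde g_i:V_{i-1}\to Z_i\otimes U_i$. Set
\[
k_i=(\Id_{Z_i}\otimes f_i)\,\widetilde g_i:V_{i-1}\to Z_i\otimes V_i .
\]
We use the notation of Section~\ref{SS:ineq} for
$Y=Z_1\otimes\cdots\otimes Z_N$. Composing $k_{i+1},\dots,k_j$, each tensored
on the left with an identity, gives a morphism
$k_{ij}:V_i\to Y_{ij}\otimes V_j$. Let $k=k_{0N}f_0$. The morphism $w$ is
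obtained from $\Id_{X_0}\otimes k$ by applying the evaluations
$X_i\otimes X_i^*\to\unit$ for $i<N$. So it is enough to prove that $k=0$.

Since $N+1>(t-1)\DD$, Theorem~\ref{T:ineq} shows that $\sum_{|J|=t}P_J$ is
invertible. It therefore suffices to prove that $(P_J\otimes\Id_{V_N})k=0$ for
each $J=\{j_1<\cdots<j_t\}$. The projection $P_J$ is a sum of morphisms which
factor through morphisms
\[
y=\Id\otimes y_1\otimes\cdots\otimes y_{t-1}\otimes\Id,\qquad
y_a:Y_{j_aj_{a+1}}\to\unit .
\]
For $i<j$, the last factor of $k_{ij}$ is $\Id\otimes f_j$. Hence
$h_a=(y_a\otimes\Id)k_{j_aj_{a+1}}$ factors through $f_{j_{a+1}}$ and lies in
$\JJ$. Likewise, the last factor of $k_{0j_1}f_0$ is $\Id\otimes f_{j_1}$. It
follows that $(y\otimes\Id_{V_N})k$ factors through
\[
\Id_{Y_{0j_1}}\otimes(h_{t-1}\cdots h_1f_{j_1}),
\]
which vanishes because $\JJ^t=0$.\qed

\section{Hopf algebras and their module algebras}\label{S:Hopf}

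\subsection{Hopf algebra preliminaries}
Our reference is \cite{Mo}. Let $H$ be a semisimple Hopf algebra over a field
$\kk$, with coproduct $\Delta(h)=h_{(1)}\otimes h_{(2)}$, counit $\epsilon$
and antipode $S$. Let $\Lambda\in H$ be the integral with
$\epsilon(\Lambda)=1$. It acts on any $H$-module $V$ as the cutting morphism,
that is, as the projection onto $V^H$. So the morphism $P_J$ of Formula
\eqref{E:PJ} is the action of an element of $H^{\otimes N}$, a tensor product
of units and of iterated coproducts of $\Lambda$. We denote this element by
$P_J$ as well.

We say that $H$ has \emph{property $B(t,N)$} if
\[
H^{\otimes N}=\sum_{|J|=t+1}P_J\,H^{\otimes N}.
\]
This asserts that a linear map between finite dimensional spaces is onto.
Hence it holds for $H$ if and only if it holds after extending the field.

\begin{lemma}\label{L:unitaryB}
If $H$ is of unitary type and of dimension $n$, then $H$ has property
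$B(t,tn)$ for every $t\geq1$.
\end{lemma}
\begin{proof}
By the remark on field extensions, we may assume that $\kk=\CC$ and that
$H$-mod is tensor equivalent to a unitary fusion category. The equivalence
preserves cutting morphisms and Frobenius--Perron dimensions, so $\DD=n$. Apply
Theorem~\ref{T:ineq} with $N=tn$ and every $X_i$ equal to the regular module.
It shows that left multiplication by $\sum_JP_J$ on $H^{\otimes N}$ is
invertible.
\end{proof}

\begin{lemma}\label{L:Binclusion}
Assume that $H$ has property $B(t,N)$. Let $A$ be an $H$-module algebra,
possibly without unit, and let $V\subset A$ be an $H$-submodule. Then, with
$V^0=\kk\subset\widehat A$,
\[
V^N\subset\sum_{0\leq j_0<\cdots<j_t\leq N}
V^{j_0}\,(V^{j_1-j_0})^H\cdots(V^{j_t-j_{t-1}})^H\,V^{N-j_t}.
\]
In particular, $A^N\subset\widehat A\,(A^H)^t\widehat A$.
\end{lemma}
\begin{proof}
Write $1=\sum_JP_Jz_J$ with $z_J\in H^{\otimes N}$. Letting this identity act
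on $V^{\otimes N}$, we get $V^{\otimes N}=\sum_JP_JV^{\otimes N}$, and
\[
P_JV^{\otimes N}=V^{\otimes j_0}\otimes(V^{\otimes(j_1-j_0)})^H\otimes\cdots
\otimes(V^{\otimes(j_t-j_{t-1})})^H\otimes V^{\otimes(N-j_t)}.
\]
The multiplication $V^{\otimes l}\to A$ is $H$-linear for $l\geq1$, so it maps
$(V^{\otimes l})^H$ into $(V^l)^H$.
\end{proof}

\subsection{Proof of Theorem \ref{T:BI} and Corollary \ref{C:BI}}
\label{SS:proofBI}
The inclusion in Theorem~\ref{T:BI} follows from Lemmas~\ref{L:unitaryB} and
\ref{L:Binclusion}. To see that the exponent is optimal, let $G$ be a group of
order $n$ and let $g_1,\dots,g_{tn}$ list each of its elements $t$ times. Let
$A$ be the algebra of strictly upper triangular matrices of size $tn$, graded
by $\deg e_{ij}=g_i^{-1}g_j$. It is a module algebra over $H=\kk^G$, and $A^H$
is spanned by the $e_{ij}$ with $i<j$ and $g_i=g_j$. A non-zero product of $t$
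such elements would involve $t+1$ equal terms of the list. So $(A^H)^t=0$,
while $A^{tn-1}\neq0$. For $G$ cyclic and $\kk=\CC$, this grading is the same
as an action of a cyclic group of order $n$.

We turn to Corollary~\ref{C:BI}. Bahturin and Linchenko \cite{BL} proved the
following for any finite dimensional Hopf algebra $H$. Suppose that there is a
function $g$ such that $(A^H)^t=0$ implies $A^{g(t)}=0$ for all $H$-module
algebras $A$. Then every $H$-module algebra whose invariants satisfy a
polynomial identity satisfies one itself. Together with Theorem~\ref{T:BI},
this gives Claim (1).

For Claim (2), let $R\subset A^H$ be the unital subalgebra generated by the
spaces $(V^i)^H$ with $i\leq n$, and let $M=\sum_{i<n}V^iR$. Since $R$ is
central, Lemma~\ref{L:Binclusion} with $t=1$ and $N=n$ gives $V^n\subset M$.
Hence $VM\subset M$, and so $M=A$. The projection $\Lambda:A\to A^H$ is
$R$-linear. Applying it, we get $A^H=\sum_{i<n}(V^i)^HR=R$.

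For Claim (3), let $n=|G|$ and $H=\mathbb QG$. The element $nP_{\{i,j\}}$ lies
in $\mathbb Z[G^n]$. It is the sum over $g\in G$ of the elements which have $g$
in the places $i+1,\dots,j$ and $1$ elsewhere. Clearing denominators in
property $B(1,n)$, we find an integer $c\geq1$ and elements
$z_{ij}\in\mathbb Z[G^n]$ such that $c=\sum_{i<j}nP_{\{i,j\}}z_{ij}$. Let this
identity act on the $n$-th tensor power of $A$ over $\mathbb Z$, and multiply.
Each term on the right yields a sum of products containing a factor
$\sum_{g\in G}g(a)\in A^G$. Thus $A^G=0$ implies $cA^n=0$.\qed

\subsection{Proof of Theorem \ref{T:CF}}\label{SS:proofCF}
The passage from a Bergman--Isaacs theorem to semiprimeness uses smash products
and duality in a standard way, compare \cite{CM,MS1}. Recall that if $K$ is a
Hopf algebra and $B$ is a unital $K$-module algebra, then $B\#K$ is a
$K^*$-module algebra via
$\varphi\cdot(b\#h)=b\#h_{(1)}\varphi(h_{(2)})$. Its algebra of invariants is
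$B$. In $B\#K$ we have
\begin{equation}\label{E:inner}
h\cdot b=h_{(1)}\,b\,S(h_{(2)})\qquad(h\in K,\ b\in B).
\end{equation}

\begin{lemma}\label{L:stable}
Assume that $K^*$ is semisimple and has property $B(1,N)$. Let $B$ be a unital
$K$-module algebra and $\mathfrak a\subset B$ an ideal with $\mathfrak a^2=0$.
Then $\mathfrak a$ is contained in a $K$-stable ideal $\mathfrak b$ with
$\mathfrak b^{N+1}=0$.
\end{lemma}
\begin{proof}
Let $E=B\#K$ and $L=\mathfrak aE=\mathfrak a\#K$. Then $L$ is a right ideal of
$E$. It is also a non-unital $K^*$-module algebra, with invariants
$\mathfrak a$. Lemma~\ref{L:Binclusion} gives
$L^N\subset\widehat L\,\mathfrak a\,\widehat L$. Therefore
\[
L^{N+1}\subset\widehat L\,\mathfrak a\,L=\widehat L\,\mathfrak a^2E=0 .
\]
As $LE\subset L$, the two-sided ideal $EL$ satisfies $(EL)^{N+1}=0$. Take
$\mathfrak b=EL\cap B$. It contains $\mathfrak a$, and it is $K$-stable by
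Formula \eqref{E:inner}.
\end{proof}

\begin{lemma}\label{L:BimpliesCF}
If a semisimple Hopf algebra $H$ has property $B(1,N)$ for some $N$, then
Claims {\rm(1)} and {\rm(2)} of Theorem~\ref{T:CF} hold for $H$.
\end{lemma}
\begin{proof}
Let $A\subset B$ be an $H$-Galois extension. Then $B$ is an $H^*$-module
algebra with invariants $A$. Let $\mathfrak a$ be an ideal of $B$ with
$\mathfrak a^2=0$. By Lemma~\ref{L:stable} with $K=H^*$, it lies in a nilpotent
$H^*$-stable ideal $\mathfrak b$. For a Galois extension, every left
$B\#H^*$-module is generated over $B$ by its invariants
\cite[Theorem 8.3.3]{Mo}. Hence $\mathfrak b=B(\mathfrak b\cap A)$, where
$\mathfrak b\cap A$ is a nilpotent ideal of $A$. If $A$ is semiprime, it
follows that $\mathfrak b=0$ and $\mathfrak a=0$. This is Claim (2).

The extension $A\subset A\#H$ is $H$-Galois, and for it $\mathfrak b\cap A$ is
$H$-stable by Formula \eqref{E:inner}. So the same argument applies when $A$ is
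only $H$-semiprime. Finally, $A^H$ is isomorphic to $\Lambda(A\#H)\Lambda$, and
a corner of a semiprime ring is semiprime. This is Claim (1).
\end{proof}

Claims (1) and (2) of Theorem~\ref{T:CF} now follow from
Lemma~\ref{L:unitaryB}. To prove Claim (3), define $H$-stable ideals
$\mathfrak n_\alpha$ of $A$ by transfinite induction. Put $\mathfrak n_0=0$,
let $\mathfrak n_{\alpha+1}/\mathfrak n_\alpha$ be the sum of the nilpotent
$H$-stable ideals of $A/\mathfrak n_\alpha$, and take unions at limit ordinals.
The sequence stabilizes at an ideal $\mathfrak n$ such that $A/\mathfrak n$ is
$H$-semiprime. If $\mathfrak c$ is a nilpotent $H$-stable ideal, then
$\mathfrak c\#H$ is a nilpotent ideal. So by induction,
\[
\mathfrak n\subset\rad(A)\qquad\text{and}\qquad
\mathfrak n\#H\subset\rad(A\#H).
\]
Since $H^*$ is of unitary type, Lemma~\ref{L:stable} with $K=H$ shows that
$A/\mathfrak n$ is semiprime. By Claim (1), $(A/\mathfrak n)\#H$ is semiprime.
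Hence both inclusions are equalities.\qed

\section{Proof of Theorem \ref{T:braid}}\label{S:braid}

We show that $H$ has property $B(1,n^2)$. The theorem then follows from
Lemmas~\ref{L:Binclusion} and \ref{L:BimpliesCF}. The statement made after the
theorem about other fields follows as well. Indeed, a Hopf algebra in
characteristic zero has a form over a finitely generated subfield, such a
subfield embeds in $\CC$, and property $B(1,N)$ is insensitive to field
extensions.

We may assume $n>1$. Let $K=D(H)$ and $N=\dim K=n^2$. The category of finite
dimensional $K$-modules is modular of dimension $N$, and its traces and partial
traces are those of linear algebra, see \cite{EGNO}. Write $c$ for its braiding
and $M_{U,V}=c_{V,U}c_{U,V}$. A red circle is now a circle colored by the
regular module $K$. We use two standard properties of circles. First, by
modularity, a red circle around a strand cuts it:
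\begin{equation}\label{E:kill}
\ptr_K(M_{K,V}^{\pm1})=N\Lambda_V .
\end{equation}
Second, a circle slides off a strand which it only passes over. That is, for
$f\in\End(U\otimes V)$ and any module $X$,
\begin{equation}\label{E:slide}
\ptr_U\big((c_{U,X}^{-1}\otimes\Id_V)(\Id_X\otimes f)(c_{U,X}\otimes\Id_V)\big)
=\Id_X\otimes\ptr_U(f).
\end{equation}

Let $Y=K^{\otimes N}$. For a module $U$, set
\[
u_j=M_{U,Y_{0j}}\otimes\Id_{Y_{jN}},\qquad
W_U=\sum_{i,j=0}^Nu_i^{-1}u_j\in\End(U\otimes Y).
\]
For $i<j$, the hexagon axioms give
\[
u_i^{-1}u_j=(c_{U,Y_{0i}}^{-1}\otimes\Id)
(\Id_{Y_{0i}}\otimes M_{U,Y_{ij}}\otimes\Id)(c_{U,Y_{0i}}\otimes\Id),
\]
and $u_j^{-1}u_i$ is given by the same formula with $M^{-1}$ in place of $M$.
By Formulas \eqref{E:kill} and \eqref{E:slide},
\[
\ptr_K(W_K)=N\Big((N+1)\Id_Y+2\sum_{i<j}P_{\{i,j\}}\Big),
\]
where the projections are those of the category of $K$-modules. Now decompose
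$K=\unit\oplus Z$. Since $W_U$ is natural in $U$ and $W_\unit=(N+1)^2\Id_Y$, we
obtain
\begin{equation}\label{E:sum}
2N\sum_{i<j}P_{\{i,j\}}=(N+1)\Id_Y+\ptr_Z(W_Z).
\end{equation}

The next lemma replaces the positivity of the partial trace. Its proof averages
over many independent circles, as in de Finetti's theorem.

\begin{lemma}\label{L:spec}
All eigenvalues of $F=(\dim Z)^{-1}\ptr_Z(W_Z)$ lie in the real interval
$T=[0,(N+1)^2]$.
\end{lemma}
\begin{proof}
Fix $r\geq1$. For $1\leq k\leq r$, put $X=Z^{\otimes(r-k)}$ and
\[
W_k=\Id_{Z^{\otimes(k-1)}}\otimes
\big((c_{Z,X}^{-1}\otimes\Id_Y)(\Id_X\otimes W_Z)(c_{Z,X}\otimes\Id_Y)\big)
\in\End(Z^{\otimes r}\otimes Y).
\]
The subspace $Z^{\otimes r}\otimes Y$ of $K^{\otimes(r+N)}$ is stable under the
pure braid group. By hypothesis it therefore has an invariant inner product. We
can write $W_k=(\sum_jg_j^{-1})(\sum_jg_j)$, where $g_0,\dots,g_N$ are the
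actions of pure braids. Hence $0\leq W_k\leq(N+1)^2$.

Let $\tau$ denote the trace of an operator divided by the dimension of the
space on which it acts. If $k_1,\dots,k_s$ are distinct, then
\begin{equation}\label{E:moment}
\tau(W_{k_1}\cdots W_{k_s})=\tau(F^s).
\end{equation}
To see this, take normalized partial traces over the copies of $Z$ from left to
right. When we reach the $k$-th copy, all remaining factors of the product act
on it as the identity, except for $W_k$ if it occurs. By Formula
\eqref{E:slide}, the normalized partial trace replaces this $W_k$ by
$\Id\otimes F$. At the end we are left with $F^s$.

Let $\rho_r=\frac1r\sum_kW_k$. It is self-adjoint with spectrum in $T$. Expand
$\tau(\rho_r^s)$ as an average of $r^s$ terms. Each has absolute value at most
$(N+1)^{2s}$, and the proportion of terms with a repeated index tends to $0$ as
$r\to\infty$. By Formula \eqref{E:moment}, $\tau(\rho_r^s)$ tends to
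$\tau(F^s)$. Consequently,
\[
|\tau(p(F))|\leq\max_T|p|\qquad\text{for every polynomial }p .
\]
Suppose that $F$ has an eigenvalue $\lambda\notin T$. The union of $T$ and the
spectrum of $F$ has connected complement in $\CC$. By Runge's theorem, there are
polynomials tending to $1$ at $\lambda$ and uniformly to $0$ on the rest of this
union. For these, $\tau(p(F))$ tends to the algebraic multiplicity of $\lambda$
divided by $\dim Y$. This limit is positive, which contradicts the last
inequality.
\end{proof}

By Formula \eqref{E:sum} and Lemma~\ref{L:spec}, the operator
$\sum_{i<j}P_{\{i,j\}}$ is invertible. So $K^{\otimes N}$ is spanned by the
subspaces
\[
K^{\otimes i}\otimes(K^{\otimes(j-i)})^K\otimes K^{\otimes(N-j)},
\qquad 0\leq i<j\leq N .
\]
Since $H$ is a Hopf subalgebra of $K$, every $K$-invariant vector is
$H$-invariant. Since $H$ is semisimple, there is an $H$-linear projection of
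$K$ onto $H$. Its $N$-th tensor power maps the subspace above into
$H^{\otimes i}\otimes(H^{\otimes(j-i)})^H\otimes H^{\otimes(N-j)}$. These
subspaces therefore span $H^{\otimes N}$, which is property $B(1,N)$ for
$H$.\qed

\end{document}
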